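\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\wh}{\widehat}
\def\co{\colon\thinspace}
\def\dfn#1{{\em #1}}

\title{Liouville structures on bundles over closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the product of any Liouville domain with any closed oriented surface of genus at least two is again a Liouville domain. We also show that any bundle of Liouville domains over a product of closed surfaces becomes a Liouville domain once enough genus is added to the base.
\end{abstract}

\maketitle

\section{Introduction}

The existence problem for contact structures was solved in dimension 5 by Casals, Pancholi and Presas \cite{CPP} and by Etnyre \cite{Et12}, and in all dimensions by Borman, Eliashberg and Murphy \cite{BEM}. Much less is known about the symplectic manifolds that contact manifolds bound. A \dfn{Liouville domain} is a compact manifold $W^{2n}$ with a 1--form $\lambda$ such that $d\lambda$ is symplectic and the vector field $Z$ defined by $\iota_Zd\lambda=\lambda$ points out of $W$ along $\partial W$. The form $\lambda$ then restricts to a contact form on $\partial W$, and the basic existence question asks which almost complex manifolds with boundary are Liouville domains.

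For $n\geq 3$ Eliashberg \cite{El90,CE} showed that there is no obstruction if $W$ has only handles of index at most $n$. The resulting domains are Weinstein. At the other extreme are manifolds that need handles of index $2n-2$ or $2n-1$, such as a disk bundle over a closed manifold or a manifold with disconnected boundary. These cannot be reached by taking products with a disk, since that raises the codimension of the spine by two. A product with a closed surface keeps the codimension, but the product symplectic form is not exact. Our main result is that such a product is a Liouville domain nevertheless.

\begin{thm}\label{main}
If $F$ is a Liouville domain of positive dimension and $\Sigma$ is a closed oriented surface of genus at least $2$, then $F\times\Sigma$ is a Liouville domain. Its symplectic form restricts to the given one on each $F\times\{pt\}$, and is homotopic through non-degenerate $2$--forms to the product form.
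\end{thm}

The bound on the genus is sharp, see Remark~\ref{sharp}. There is also a twisted version. A \dfn{Liouville fibration} is a bundle with compact fibers, together with a smoothly varying Liouville domain structure on each fiber. A \dfn{pinch map} $\Sigma\to S$ of closed connected oriented surfaces is a degree one map that collapses a subsurface with connected boundary to a point.

\begin{thm}\label{twisted}
Let $E\to S_1\times\cdots\times S_k$ be a Liouville fibration over a product of closed connected oriented surfaces. Then there are pinch maps $\Sigma_i\to S_i$ such that the pull-back of $E$ to $\Sigma_1\times\cdots\times\Sigma_k$ is a Liouville domain. One can take for $\Sigma_1$ any surface of sufficiently large genus, then for $\Sigma_2$ any surface of sufficiently large genus, and so on.
\end{thm}

The Liouville forms on an oriented surface with boundary form a convex set. So Theorem~\ref{twisted} applies to \emph{every} oriented bundle of compact connected surfaces with non-empty boundary, whatever its monodromy and characteristic classes.

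\begin{cor}\label{cor}
Let $n\geq 2$.
\begin{enumerate}
\item The manifold $F\times\Sigma_1\times\cdots\times\Sigma_{n-1}$ is a Liouville domain whenever $F$ is a connected oriented surface with non-empty boundary and the $\Sigma_i$ are closed oriented surfaces of genus at least $2$.
\item There are Liouville domains $W^{2n}$ with a class $U\in H^2(W,\partial W)$ for which $U^n$ is non-zero and has either prescribed sign.
\item Every finitely presented group is the fundamental group of a Liouville domain $W^{2n}$ with connected boundary for which $\pi_1(\partial W)\to\pi_1(W)$ is trivial.
\end{enumerate}
\end{cor}

For comparison, the map in (3) is onto for every Weinstein domain, and the group in (2) vanishes for every Weinstein domain with $n\geq 3$.

The earlier examples with handles of the top two indices come mostly from homogeneous spaces and hyperbolic dynamics. McDuff \cite{McD} found the first Liouville domain with disconnected boundary, and Geiges \cite{Ge} and Mitsumatsu \cite{Mi} found more in dimensions 4 and 6. Massot, Niederkr\"uger and Wendl \cite{MNW} used number fields to give examples in all dimensions, and Huang \cite{Hu} gave a dynamical construction. Massoni \cite{Ma} obtained Liouville structures on $[-1,1]\times M^3$ from hypertaut foliations. His result, and Gompf's Stein structures on disk bundles \cite{Go98}, overlap with the 4--dimensional case of our theorems. Eliashberg and Murphy \cite{EM} allow handles of every index below $2n$, but only on cobordisms with an overtwisted concave end. On the contact side, Bourgeois \cite{Bo} showed that $Y\times T^2$ is a contact manifold whenever $Y$ is, and Bowden, Gironella and Moreno \cite{BGM} found strong obstructions to filling his structures. By contrast, Theorem~\ref{main} fills a contact structure on $Y\times\Sigma$ whenever $Y$ is Liouville fillable and $\Sigma$ has genus at least 2.

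The proofs use the coupling construction of Thurston \cite{Th} and Weinstein \cite{We}, in a form close to Lerman's for contact fiber bundles \cite{Le}. This reduces the problem to finding a connection with positive curvature. Thurston gets positivity from a large area form on the base, which destroys exactness. We get it from Poisson brackets on the fiber, one bracket for each handle of the base. In Section~\ref{sec:brackets} we show that on any Liouville domain some sum of two brackets is everywhere positive. In Section~\ref{sec:connections} we turn such a sum into a connection, and in Section~\ref{sec:proofs} we prove the results above.

The link between curvature over a surface and commutators is an old one. It underlies the Milnor--Wood inequality, Giroux's work on circle bundles \cite{Gi} and Entov's work on commutator length \cite{En}, and Bourgeois's form may be viewed as coming from a single bracket. The last extension step of \cite{Et12} builds a positive connection over a disk by contracting a loop of overtwisted structures. Proposition~\ref{fill} plays the same role here, with genus taking the place of overtwistedness.

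\begin{remark}
These results fall short of a general existence theorem for Liouville domains. They treat fibered manifolds and assume that the fiber is already Liouville, and Theorem~\ref{twisted} changes the base. Some change of the base is necessary, since by the adjunction inequality a disk bundle of large Euler number over a fixed surface is not Liouville.
\end{remark}

\section{Preliminary results and recollections}

We first fix notation for functions on a Liouville fibration, and then compute the curvature of the connections we will use.

\subsection{Homogeneous functions}

Let $F$ be a Liouville fibration over a closed manifold $X$, with fibers of dimension $2m\geq 2$. When $X$ is a point this is just a Liouville domain. We treat $X$ as a space of parameters, so exterior derivatives never act in the $X$--direction. Write $\lambda$ for the fiberwise Liouville form, $\omega=d\lambda$, and $Z$ for the Liouville vector field. The completion is $\wh F=F\cup(\partial F\times[0,\infty))$. On its end $\lambda=e^t\alpha$, where $\alpha=\lambda|_{\partial F}$, and $Z=\partial_t$.

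A function or form $\beta$ on $\wh F$ is \dfn{homogeneous} if $\mathcal L_Z\beta=\beta$ outside a compact set. Let $\HH$ be the space of homogeneous functions. If $\kappa\in\HH$ is positive, then $h/\kappa$ is bounded for every $h\in\HH$.

Define $X_f$ by $\iota_{X_f}\omega=-df$ and set $\{f,g\}=X_f(g)$, so that
\begin{equation}\label{eq:bracket}
m\,df\wedge dg\wedge\omega^{m-1}=\{f,g\}\,\omega^m.
\end{equation}
If $f\in\HH$ then $X_f$ commutes with $Z$ outside a compact set. Hence $\HH$ is closed under the Poisson bracket.

\subsection{Connections and curvature}

Let $E\to S$ be a Liouville fibration over a closed oriented surface. A \dfn{connection form} is a homogeneous 1--form $\Lambda$ on $\wh E$ that restricts to $\lambda$ on the fibers. These exist by a partition of unity argument. Since $\Lambda(Z)=\lambda(Z)=0$, we have
\begin{equation}\label{eq:Z}
\iota_Zd\Lambda=\Lambda\quad\text{outside a compact set.}
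\end{equation}
The \dfn{horizontal} distribution is the $d\Lambda$--orthogonal complement of the fibers. Horizontal lifts of vector fields on $S$ commute with $Z$ outside a compact set, so parallel transport is always defined.

The \dfn{curvature} $K(\Lambda)$ is the restriction of $d\Lambda$ to the horizontal distribution. We view it as a 2--form on $S$ depending on a point of the fiber. It is characterized by
\[
(d\Lambda)^{m+1}=(m+1)\,\omega^m\wedge K(\Lambda).
\]
We call $\Lambda$ \dfn{positive} if $K(\Lambda)$ is everywhere a positive area form.

\begin{lem}\label{positive}
If $\wh E$ has a positive connection form $\Lambda$, then $E$ is a Liouville domain. When $E=F\times S$, the form $d\Lambda$ is homotopic through non-degenerate forms to the product form.
\end{lem}

\begin{proof}
Positivity makes $d\Lambda$ symplectic, and by \eqref{eq:Z} its Liouville field is $Z$ outside a compact set. So for large $T$ the set $E\cup\{t\leq T\}$, which is diffeomorphic to $E$, is a Liouville domain. A 2--form that restricts to $\omega$ on the fibers and has positive curvature is determined by a horizontal distribution and a positive function. The space of such data is contractible.
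\end{proof}

On a product $\wh F\times S$ a connection form is $\lambda+H$, where $H$ is a 1--form on $S$ with values in $\HH$. We write $K(H)$ for its curvature.

\begin{lem}\label{formulas}
\begin{enumerate}
\item If $H=h_1\,dx+h_2\,dy$ in local coordinates on $S$, then
\[
K(H)=\bigl(\partial_xh_2-\partial_yh_1-\{h_1,h_2\}\bigr)\,dx\wedge dy.
\]
In particular, if $H=\sum h_j\beta_j$ with $h_j\in\HH$ and $\beta_j\in\Omega^1(S)$, then
\[
K(H)=\sum_j h_j\,d\beta_j-\sum_{j<l}\{h_j,h_l\}\,\beta_j\wedge\beta_l.
\]
\item If $\Lambda$ is a connection form on $\wh E$, $\kappa$ is a homogeneous function on $\wh E$ and $\theta\in\Omega^1(S)$, then
\[
K(\Lambda+\kappa\theta)=K(\Lambda)+\kappa\,d\theta+d^{h}\kappa\wedge\theta,
\]
where $d^h\kappa$ is the derivative of $\kappa$ along the horizontal distribution of $\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), write $d_F$ for the differential along the fiber. The top power of $d(\lambda+H)$ is
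\[
(m+1)\bigl[(\partial_xh_2-\partial_yh_1)\,\omega^m-m\,d_Fh_1\wedge d_Fh_2\wedge\omega^{m-1}\bigr]\wedge dx\wedge dy,
\]
and we apply \eqref{eq:bracket}. For (2), the form $d(\kappa\theta)$ has square zero because $S$ is a surface. So the top power changes by $(m+1)(d\Lambda)^m\wedge d(\kappa\theta)$, which gives the formula.
\end{proof}

\begin{lem}\label{radial}
Let $\Lambda$ be a connection form over a disk with polar coordinates $(r,\vartheta)$, and let $F$ be the central fiber. Trivialize the bundle by parallel transport along rays. Then
\[
\Lambda=\lambda+h\,d\vartheta+d\varphi,
\]
where $h(r,\vartheta)\in\HH$ and $\varphi$ has compact support. The curvature is $\partial_rh\,dr\wedge d\vartheta$.
\end{lem}

\begin{proof}
For a horizontal vector field $V$, the form $\mathcal L_V\Lambda$ agrees with $d(\Lambda(V))$ on the fibers. By \eqref{eq:Z} we have $\Lambda(V)=d\Lambda(Z,V)=0$ outside a compact set. Integrating along rays gives a compactly supported $\varphi$ such that $\Lambda-d\varphi$ restricts to $\lambda$ on every fiber. Thus $\Lambda-d\varphi=\lambda+h_r\,dr+h\,d\vartheta$ with homogeneous coefficients. Since $\partial_r$ is horizontal, $d_Fh_r=0$, and a locally constant homogeneous function is zero. The curvature is given by Lemma~\ref{formulas}.
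\end{proof}

\section{Sums of Poisson brackets}\label{sec:brackets}

On a closed symplectic manifold every Poisson bracket has mean zero. In this section we show that on a Liouville domain a sum of brackets can be positive, and that two brackets are enough.

\subsection{Positive sums}

Here $F\to X$ is any Liouville fibration over a closed manifold.

\begin{lem}\label{sum}
Suppose the differentials of $l_1,\dots,l_N\in\HH$ span the cotangent space of the fiber at every point of $\wh F$. Then there are $u_1,\dots,u_N\in\HH$ with $\sum\{l_j,u_j\}>0$ everywhere.
\end{lem}

\begin{proof}
Let $\psi$ be a positive function that is constant on $F$, is a non-decreasing function of $t$ on the end, and equals $e^t$ for large $t$. The $X_{l_j}$ span the tangent space of the fiber, so at each point we can solve
\[
\sum u_jX_{l_j}=\psi Z.
\]
Take the solution that minimizes $\sum u_j^2$. It is smooth and depends linearly on the right hand side. Outside a compact set the $X_{l_j}$ are invariant under the flow of $Z$ and $\psi Z=e^tZ$, so $u_j\in\HH$. Now take divergences with respect to $\omega^m$. Hamiltonian vector fields have divergence zero and $Z$ has divergence $m$, so
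\[
\sum\{l_j,u_j\}=Z\psi+m\psi>0.\qedhere
\]
\end{proof}

Functions $l_j$ as in the lemma always exist. Take cut-offs of $e^t$ and of $e^ty_i$, where the $y_i$ are the components of an embedding of $\partial F$ in Euclidean space, and add finitely many compactly supported functions.

\subsection{Two brackets suffice}

Now let $F$ be a single Liouville domain. The next lemma is a Hamiltonian version of Lobry's theorem \cite{Lo} that a generic pair of vector fields is bracket generating.

\begin{lem}\label{generic}
There are $f,g\in\HH$ such that the differentials of the functions
\[
l_j=X_f^{\,j}(g),\qquad 0\leq j\leq 8m-2,
\]
span $T^*\wh F$ at every point.
\end{lem}

\begin{proof}
Choose a Morse function $f$ on $\wh F$ that equals $e^t$ on a neighborhood of $\{t\geq0\}$. Hamiltonian matrices with distinct eigenvalues are dense. So after perturbing the Hessians we may assume that the linearization of $X_f$ at each critical point has $2m$ distinct eigenvalues. Call a point \dfn{good} for $g$ if the $dl_j$ span there. This is an open condition.

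We will use the following observation twice. The $4m$--tuples that fail to span a $2m$--dimensional vector space form a finite union of submanifolds of codimension at least $2m+1$. Let $g$ range over a finite-dimensional affine space, and let $M\subset\wh F$ be a submanifold. Suppose that at each point of $M$ the map
\begin{equation}\label{eq:tuple}
g\mapsto(dl_0,dl_2,\dots,dl_{8m-2})
\end{equation}
is onto the space of $4m$--tuples of covectors. Since $\dim M\leq 2m$, parametric transversality shows that for almost every $g$ all points of $M$ are good.

First consider the end, where $X_f$ is the Reeb field $R$ of $\alpha$. If $g=e^tG$ with $G\in C^\infty(\partial F)$, then $l_j=e^tR^jG$. Choose local coordinates $(s,w_i)$ on $\partial F$ with $R=\partial_s$. The components of $dl_j$ at $t=0$ are
\[
\partial_s^jG,\qquad\partial_s^{j+1}G,\qquad\partial_s^j\partial_{w_i}G.
\]
As $j$ runs over the even numbers these are distinct partial derivatives of $G$. Let $G$ range over a finite-dimensional space that surjects onto the $8m$--jets at every point of $\partial F$. Then \eqref{eq:tuple} is onto along $M=\partial F$. So for some $G$ all points of $\partial F$ are good, and by homogeneity so are all points with $t\geq0$.

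Extend $e^tG$ to $g_0\in\HH$. There is a compact set $F_0\subset\operatorname{int}F$ such that every point outside $\operatorname{int}F_0$ is good for $g_0$. Let $V$ be a finite-dimensional space of functions, compactly supported in $\operatorname{int}F$, that surjects onto the $8m$--jets at every point of an open set $O\supset F_0$. We take $g=g_0+v$ with $v\in V$. For small $v$ the points outside $\operatorname{int}F_0$ stay good.

At a point of $O$ where $X_f\neq0$, choose coordinates with $X_f=\partial_s$. The components of $dl_j$ are $\partial_s^{j+1}g$ and $\partial_s^j\partial_{w_i}g$, so \eqref{eq:tuple} is again onto. Hence for almost every $v$ all such points are good. At each of the finitely many critical points of $f$ in $O$ we have $dl_j=dg\circ A^j$, where $A$ is the linearization of $X_f$. Since $A$ has distinct eigenvalues, these covectors span for almost every value of $dg$. Thus almost every small $v$ has the required property.
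\end{proof}

\begin{prop}\label{two}
For any Liouville domain there are $f_1,g_1,f_2,g_2\in\HH$ such that $\{f_1,g_1\}+\{f_2,g_2\}>0$ everywhere on $\wh F$.
\end{prop}

\begin{proof}
Take $f$, $g$ and $l_j$ from Lemma~\ref{generic}, and let $\mathcal B=\{f,\HH\}+\{g,\HH\}$. We claim that $\{l_j,\HH\}\subset\mathcal B$ for all $j$. This is clear for $l_0=g$. As $l_{j+1}=\{f,l_j\}$, the Jacobi identity gives
\[
\{l_{j+1},u\}=\{f,\{l_j,u\}\}-\{l_j,\{f,u\}\},
\]
and the claim follows by induction. By Lemma~\ref{sum} the vector space $\mathcal B$ contains a positive function.
\end{proof}

\section{Positive connections over surfaces}\label{sec:connections}

In this section $F\to X$ is a Liouville fibration over a closed manifold, and $f_i,g_i\in\HH$, $1\leq i\leq N$, are functions for which
\[
\kappa=\sum_{i=1}^N\{f_i,g_i\}
\]
is positive. We construct positive connections on trivial bundles, first over closed surfaces and then over surfaces with boundary.

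\subsection{Closed surfaces}

\begin{prop}\label{closed}
Let $\Sigma$ be a closed connected oriented surface of genus at least $N$. Then there is an $\HH$--valued $1$--form $H$ on $\Sigma$ with $K(H)>0$. Moreover, on some closed disk $\Delta_0\subset\Sigma$ and a neighborhood of it, $H=\kappa\,\theta_0$ for a $1$--form $\theta_0$ with $d\theta_0>0$.
\end{prop}

\begin{proof}
Choose $N$ disjoint punctured tori in $\Sigma$ and a disk $\Delta_0$ disjoint from them. Let $a_i,b_i$ be closed 1--forms supported in the $i$th torus with $\int a_i\wedge b_i=1$. Let $\sigma$ be an area form of total area 1, and choose 1--forms $\tau_i$ with
\[
d\tau_i=\sigma-a_i\wedge b_i.
\]
Near $\Delta_0$ the $\tau_i$ differ by exact forms, so we may assume that they all equal $\tau_1$ there. Set
\[
H=\epsilon\sum_i(g_i\,a_i+f_i\,b_i)+\epsilon^2\sum_i\{f_i,g_i\}\,\tau_i.
\]
The forms $a_i,b_i$ are closed, and those with different indices have disjoint supports. So Lemma~\ref{formulas} gives
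\begin{align*}
K(H)&=\epsilon^2\sum_i\{f_i,g_i\}(\sigma-a_i\wedge b_i)-\epsilon^2\sum_i\{g_i,f_i\}\,a_i\wedge b_i+\epsilon^3R_3+\epsilon^4R_4\\
&=\epsilon^2\kappa\,\sigma+\epsilon^3R_3+\epsilon^4R_4,
\end{align*}
where $R_3$ and $R_4$ are $\HH$--valued 2--forms that do not depend on $\epsilon$. Both are bounded by a constant multiple of $\kappa\sigma$. Hence $K(H)>0$ for all small $\epsilon>0$. Near $\Delta_0$ we have $H=\kappa\,\theta_0$ with $\theta_0=\epsilon^2\tau_1$.
\end{proof}

\subsection{Surfaces with boundary}

The curvature just constructed is small. By using many copies we can absorb an arbitrary boundary condition.

\begin{prop}\label{fill}
Let $H=h(r,\vartheta)\,d\vartheta$ be an $\HH$--valued $1$--form on the annulus $r_1\leq r\leq 1$ with $\partial_rh>0$. Let $Q$ be a compact connected oriented surface with one boundary component, having this annulus as a collar. If the genus of $Q$ is large enough, there is an $\HH$--valued $1$--form on $Q$ with positive curvature that agrees with $H$ near $\partial Q=\{r=1\}$.
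\end{prop}

\begin{proof}
Choose $C>1$ so large that $(r-C)\kappa<h$ on the annulus. Let $\chi(r)$ be a non-decreasing function equal to 0 near $r_1$ and to 1 near 1, and set
\[
\tilde h=\chi h+(1-\chi)(r-C)\kappa.
\]
Then
\[
\partial_r\tilde h=\chi\,\partial_rh+(1-\chi)\kappa+\chi'\bigl(h-(r-C)\kappa\bigr)>0.
\]
So $\tilde h\,d\vartheta$ has positive curvature. It agrees with $H$ near $r=1$ and equals $\kappa\,(r-C)\,d\vartheta$ near $r=r_1$.

Apply Proposition~\ref{closed} to a surface of genus $N$, and let $A$ be the complement of the interior of $\Delta_0$. Near $\partial A$ the connection is $\kappa\theta_0$, and $\int_{\partial A}\theta_0=-c$, where $c=\int_{\Delta_0}d\theta_0>0$. Fix an integer $q$ with
\[
qc>2\pi(C-r_1).
\]
If $Q$ has genus at least $qN$, then $Q$ is the union of the annulus, $q$ copies of $A$, and a connected surface $P$ joining them.

Near $\partial P$ the connection is already defined and has the form $\kappa\theta$, where $d\theta>0$ and
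\[
\int_{\partial P}\theta=2\pi(r_1-C)+qc>0.
\]
Choose an area form on $P$ that has this total area and equals $d\theta$ near $\partial P$. Since $H^2(P,\partial P;\R)$ is detected by integration, $\theta$ extends to a primitive of this area form. By Lemma~\ref{formulas} we have $K(\kappa\theta)=\kappa\,d\theta>0$ on $P$.
\end{proof}

\section{Bundles over closed surfaces are Liouville}\label{sec:proofs}

We can now prove the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $\Sigma$ is connected. By Proposition~\ref{two} we can take $N=2$ in Proposition~\ref{closed}. This gives a positive connection form on $\wh F\times\Sigma$, and Lemma~\ref{positive} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{twisted}]
It is enough to prove the following statement.

\smallskip
\noindent
{\em Let $E\to X\times S$ be a Liouville fibration, with $X$ closed and $S$ a closed connected oriented surface. If $\Sigma$ has large enough genus, then the pull-back of $E$ by a pinch map $\Sigma\to S$, viewed as a bundle over $X$, has the structure of a Liouville fibration.}
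\smallskip

\noindent
Indeed, we apply this first with $S=S_1$ and $X=S_2\times\cdots\times S_k$, then to the resulting fibration with $S=S_2$, and so on until the base is a point.

As before, $X$ is a space of parameters. It is compact, so all constants below can be chosen uniformly.

\smallskip
\noindent
{\bf Step 1:} {\em Construct a connection that is positive away from a disk.}
Fix a metric on $S$ with area form $\sigma$, a connection form $\Lambda_0$, and a positive homogeneous function $\kappa_0$ on $\wh E$. By homogeneity there is a constant $c_0$ with
\[
|K(\Lambda_0)|\leq c_0\kappa_0\quad\text{and}\quad|d^h\kappa_0|\leq c_0\kappa_0.
\]

Let $\Gamma\subset S$ be a wedge of circles whose complement is an open disk. (If $S$ is a sphere, $\Gamma$ is a point.) We claim that near $\Gamma$ the form $\sigma$ has a primitive $\theta$ with $|\theta|<1/(2c_0)$. Start with a primitive $\theta'$ that vanishes at the vertex. Let $\rho\co\Gamma\to[0,1]$ vanish near the vertex and equal 1 outside a small neighborhood of it. In coordinates where an edge is $\{y=0\}$, a covector field $a(x)\,dx+b(x)\,dy$ along the edge is the restriction of the closed form $a(x)\,dx+d(y\,b(x))$. So we can subtract from $\theta'$ a closed form that equals $\rho\theta'$ along $\Gamma$. The result equals $(1-\rho)\theta'$ along $\Gamma$, which is as small as we like. This proves the claim.

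Extend $\theta$ arbitrarily over $S$ and set $\Lambda=\Lambda_0+C\kappa_0\theta$. By Lemma~\ref{formulas}, near $\Gamma$ we have
\[
K(\Lambda)\geq(C/2-c_0)\,\kappa_0\,\sigma.
\]
Fix $C>2c_0$. Then $\Lambda$ is positive over a neighborhood of $\Gamma$. So there is a closed disk $\Delta=\{r\leq1\}$ in $S$ and a number $0<r_1<1$ such that $\Lambda$ is positive over the complement of $\{r<r_1\}$.

\smallskip
\noindent
{\bf Step 2:} {\em Replace the disk by a surface of large genus.}
Let $F\to X$ be the restriction of $E$ to the center of $\Delta$. By Lemma~\ref{radial}, over a neighborhood of $\Delta$ we have
\[
\Lambda=\lambda+h\,d\vartheta+d\varphi,
\]
with $\partial_rh>0$ for $r\geq r_1$. Cut $\varphi$ off outside a neighborhood of $\Delta$ and subtract its differential from $\Lambda$. This changes neither $d\Lambda$ nor the behavior of $\Lambda$ outside a compact set, and these are all that Lemma~\ref{positive} uses. So we may assume that $\varphi=0$ over $\Delta$.

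Lemma~\ref{sum} provides a positive sum of brackets on $\wh F$. By Proposition~\ref{fill}, for any $Q$ of large enough genus we can replace $\wh F\times\Delta$ by $\wh F\times Q$ and extend $\Lambda$ over it with positive curvature.

\smallskip
\noindent
{\bf Step 3:} {\em Identify the result.}
The new bundle is the pull-back of $\wh E$ by the pinch map from $\Sigma=(S\setminus\Delta)\cup Q$ to $S$. The trivialization of Lemma~\ref{radial} respects $Z$ outside a compact set, so this identification does too. For each $x\in X$ we now have a positive connection form over $\{x\}\times\Sigma$, and it depends smoothly on $x$. Lemma~\ref{positive}, with one value of $T$ for all $x$, gives a Liouville fibration over $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Item (1) follows from $n-1$ applications of Theorem~\ref{main}.

For (2), apply Theorem~\ref{twisted} to the disk bundle over $(S^2)^{n-1}$ with Euler class $e=\pm x_1+x_2+\cdots+x_{n-1}$, where $x_i$ is the generator of the $i$th factor. Pinch maps have degree one, so the Thom class $U$ of the pull-back satisfies $U^n=e^{n-1}=\pm(n-1)!$.

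For (3), let $G$ be a finitely presented group. We first find a closed oriented surface $\overline F$ and non-separating simple closed curves $c_1,\dots,c_q$ such that $G$ is the quotient of $\pi_1(\overline F)$ by the normal closure of the $c_j$. This is a standard device, compare \cite{ABKP,Go95}. Start with a surface whose genus is the number of generators. Killing one curve on each handle leaves a free group, and we represent the relators by immersed loops. Add a handle at each double point so that the loops become embedded. Make each loop pass once over one more new handle so that it does not separate. For the $c_j$ take the curves killed at the start, these loops, and the two standard curves on every new handle.

Let $F$ be $\overline F$ minus a small open disk. Form the $F$--bundle over a surface of genus $q$ whose monodromy along the two curves of the $j$th handle is the Dehn twist $D_j$ about $c_j$ and the identity. Theorem~\ref{twisted} turns this into a Liouville domain $W_0$, which is an $F$--bundle over a closed surface $\Sigma$ with $\partial W_0=\partial F\times\Sigma$. The boundary contains a section, so
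\[
\pi_1(W_0)\big/\langle\!\langle\pi_1(\partial W_0)\rangle\!\rangle\cong
\pi_1(\overline F)\big/\langle\!\langle\,\gamma^{-1}D_j(\gamma)\,\rangle\!\rangle,
\]
where $\gamma$ ranges over all based loops. Each $\gamma^{-1}D_j(\gamma)$ lies in the normal closure of $c_j$, and it is conjugate to $c_j^{\pm1}$ when $\gamma$ crosses $c_j$ once. So this quotient is $G$.

Multiply $W_0$ by $n-2$ closed surfaces of genus 2. By Theorem~\ref{main} the product is a Liouville domain, and the quotient above is unchanged. Finally attach Weinstein 2--handles \cite{CE} along isotropic circles that generate the fundamental group of the boundary. The result $W$ has connected boundary and fundamental group $G$. Every loop in $\partial W$ can be pushed off the handles into the old boundary, so it is null-homotopic in $W$.
\end{proof}

\begin{remark}\label{sharp}
Theorem~\ref{main} fails in genus 0 and 1 when $F$ is an annulus. Suppose $[-1,1]\times M$ were a Liouville domain, where $M$ is $S^1\times S^2$ or $T^3$. Close off one end with a symplectic cap having $b_2^+>0$, as provided by \cite{EH}. This gives a strong filling of the other end with $b_2^+>0$. But every strong filling of $S^1\times S^2$ or $T^3$ is diffeomorphic to a blow-up of $S^1\times D^3$ or $T^2\times D^2$ respectively, see \cite{Wen}, and these have $b_2^+=0$.
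\end{remark}

\begin{remark}
The contact structure on $\partial F\times\Sigma$ in Theorem~\ref{main} can be chosen to depend only on the contact manifold $Y=\partial F$. Outside a compact set, all the functions in Section~\ref{sec:brackets} are determined by a contact form on $Y$ and the function $G$ from the proof of Lemma~\ref{generic}. By Gray's theorem the choice of a small $\epsilon$ in Proposition~\ref{closed} does not affect the isotopy class. So there is a single contact structure on $Y\times\Sigma$ that is filled by $F\times\Sigma$ for every Liouville filling $F$ of $Y$.
\end{remark}

\end{document}
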